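\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage[width=5.65in,height=8.15in,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ser}[1]{(\!(#1)\!)}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\ed}{ergdim}

\begin{document}

\title[Ergodic dimension of hyperbolic lattices]%
{Ergodic dimension of real hyperbolic lattices and
arrangements of geodesic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

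\begin{abstract}
We study contractible complexes on which lattices in $\SO(n,1)$ act in
the sense of measured group theory. We prove that, for $n\ge 5$, the least
dimension of such a complex is $\lceil n/2\rceil$, which answers a question
of Gaboriau and No\^us in this range. The argument starts from Chen's
recent solution of the $\F_p$-Singer conjecture for virtually RFRS
hyperbolic manifolds, and passes through a vanishing theorem for
arrangements of totally geodesic hypersurfaces. It also shows that the
group of a closed arithmetic hyperbolic $2m$-manifold of simplest type
virtually maps onto $\Z^2$ with kernel of type $\FP_{m-1}$ over the
integers.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

\subsection{Ergodic dimension and $\ell^2$-Betti numbers}

A group may act on a random contractible complex whose dimension is smaller
than its cohomological dimension. Surface groups, for instance, act on
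random trees. Gaboriau \cite{Ga} introduced an invariant which measures
this phenomenon.

Let $\Gamma$ be a countable group, acting freely on a standard probability
space $X$ and preserving the measure. Consider measurable,
$\Gamma$-equivariant families $(\Sigma_x)_{x\in X}$ of countable,
contractible simplicial complexes, for which the action on the vertices has
a measurable fundamental domain. The {\em ergodic dimension}\/
$\ed(\Gamma)$ is the least dimension of such a family, taken over all
choices of $X$. It has the following properties; see
\cite[Cor.~3.17, Cor.~5.9, \S6]{Ga} for the first two, and
\cite[Thm.~1.6]{GN} for the third.
\begin{enumerate}
\item[(E1)] Measure equivalent groups, such as two lattices in the same
Lie group, have the same ergodic dimension.
\item[(E2)] If $H\le \Gamma$, then $\ed(H)\le\ed(\Gamma)$. Moreover,
$\beta^{(2)}_j(\Gamma)=0$ for $j>\ed(\Gamma)$.
\item[(E3)] If $\ed(\Gamma)\le d$ and $\beta^{(2)}_d(H)\ne0$ for some
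$H\le\Gamma$, then $\beta^{(2)}_d(\Gamma)\neq0$.
\end{enumerate}
Thus $\ell^2$-Betti numbers supply lower bounds. An upper bound, on the
other hand, calls for the construction of a random complex.

\subsection{Real hyperbolic lattices}

Conley, Gaboriau, Marks, and Tucker-Drob \cite[\S6]{CGMT} proved that the
group of a closed aspherical $n$-manifold, $n\geq 2$, has ergodic dimension
at most $n-1$, by deleting a one-ended forest from the dual graph of a
triangulation. For hyperbolic manifolds of dimensions $2$ and $3$ this
bound is sharp. Gaboriau and No\^us \cite[Question~7.1]{GN} asked whether
the true value for a closed hyperbolic $n$-manifold is $n/2$ when $n$ is
even and $(n+1)/2$ when $n$ is odd. Our main result confirms this for
$n\ge 5$.

\begin{theorem}
\label{thm:main}
Let $\Gamma$ be a lattice in $\SO(n,1)$, where $n\ge5$. Then
$\ed(\Gamma)=\lceil n/2\rceil$.
\end{theorem}

We do not settle the case $n=4$. There the value is $2$ or $3$, and our
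method gives only the cohomological form of the expected answer; see
Remark~\ref{rem:four}.

\begin{corollary}
\label{cor:main}
Let $\Gamma$ be a lattice in $\SO(n,1)$, where $n\ge5$.
\begin{enumerate}
\item Every subgroup $H\le\Gamma$ has $\beta^{(2)}_j(H)=0$ for all $j>n/2$.
\item If $\Gamma$ is measure equivalent to a lattice in $\SO(n',1)$, with
$n'\geq 2$, then $n'=n$.
\end{enumerate}
\end{corollary}

The upper bound in Theorem~\ref{thm:main} comes from a vanishing theorem.
Given a countable $\Gamma$-module $E$, let $L^0(X,E)$ be the group of
measurable maps $X\to E$ modulo null sets, with the action
$(gf)(x)=gf(g^{-1}x)$.

\begin{theorem}
\label{thm:L0}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type, of
dimension $2m\ge4$. There is a subgroup $\Gamma\le\pi_1(M)$ of finite
index, with a free, measure-preserving action on a standard probability
space $X$, such that
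\[
H^j(\Gamma;L^0(X,E))=0
\]
for all $j>m$ and all countable $\Gamma$-modules $E$.
\end{theorem}

\subsection{Algebraic fibering over the integers}

Extending Agol's criterion for $3$-manifolds \cite{Ag}, Kielak \cite{Ki}
and Fisher \cite{Fi} related the $\ell^2$-Betti numbers of a residually
finite rationally solvable (RFRS) group to its virtual maps onto $\Z$. If
the group is of type $\FP_d(\kk)$ and these numbers, taken over the field
$\kk$, vanish through degree $d$, then one such map has kernel of type
$\FP_d(\kk)$. In a recent preprint, Chen \cite{Ch} showed that for
hyperbolic manifolds with virtually RFRS fundamental group they vanish
outside the middle degree, over every field. We use this theorem in an
essential way. Its proof relies in turn on work of Avramidi, Okun, and
Schreve \cite{AOS}, and on a preprint of Goel about Dirichlet $L$-values.

For our purposes we need quotients of higher rank, and kernels with
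finiteness properties over $\Z$. Throughout, $\FP_d$ means $\FP_d(\Z)$.

\begin{theorem}
\label{thm:fiber}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type, of
dimension $n\geq 4$. There is a subgroup $\Gamma\le \pi_1(M)$ of finite
index, with linearly independent characters
$\chi_1,\dots,\chi_n\colon\Gamma\to\Z$, such that the group
\[
\Gamma_c=\ker\chi_1\cap\dots\cap\ker\chi_c
\]
is of type $\FP_{\lfloor (n-c)/2\rfloor}$ for each $2\le c\le n$.
\end{theorem}

In particular, if $n=2m$, then $\Gamma$ maps onto $\Z^2$ with kernel of
type $\FP_{m-1}$. Such a kernel cannot be of type $\FP_m$, because
$\beta_m^{(2)}(\Gamma)\ne0$.

The characters $\chi_i$ are dual to combinations of totally geodesic
hypersurfaces. In \S\ref{sect:arr} we show that the common kernel of any
$c\geq 2$ such characters has no $\ell^2$-homology in degrees up to
$(n-c)/2$, over any field. In \S\ref{sect:fiber} we convert this into
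finiteness over $\Z$, by playing a rational contraction in one direction
against $p$-adic contractions inside its kernel. In \S\ref{sect:apps} we
use coalescing random walks to gain one degree of vanishing in measurable
homology from each quotient $\Gamma_{2i-2}/\Gamma_{2i}\cong\Z^2$.

\section{Arrangements of geodesic hypersurfaces}
\label{sect:arr}

\subsection{Homology with coefficients in division rings}

If $H$ is a group and $\Z H\to S$ is a ring homomorphism, we write
$H_*(H;S)$ for the homology of $S\otimes_{\Z H}P$, where $P$ is a free
resolution of $\Z$.

Let $G$ be a subgroup of a finitely generated right-angled Artin group, and
let $\kk$ be a field. Then $\kk G$ embeds in its Hughes-free division ring
$D_G$, and for $H\le G$ the division closure of $\kk H$ is $D_H$. Set
$b_j(H;\kk)=\dim_{D_H}H_j(H;D_H)$. This number vanishes if and only if
$H_j(H;D_G)=0$. We recall three facts; see \cite[\S3]{OS} for the first
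two and \cite[Thm.~1.2]{JZ} for the last.
\begin{enumerate}
\item[(D1)] The vanishing of $b_j(H;\kk)$ is equivalent to its vanishing
for a subgroup of finite index.
\item[(D2)] If $K\lhd H$ and $H/K\cong\Z^s$, then $D_H$ is the Ore ring of
fractions of the crossed product $D_K*(H/K)$.
\item[(D3)] If $K_1\ge K_2\ge\cdots$ are normal subgroups of $G$ with
trivial intersection and poly-$\Z$ quotients, then the rank over $D_G$ of a
matrix with entries in $\kk G$ equals its rank over the Ore ring of
fractions of $\kk[G/K_l]$, for all large $l$.
\end{enumerate}

Subgroups of $G$ are virtually RFRS by \cite{Ag}, so the next result
applies to them.

\begin{theorem}[{\cite[Thm.~1.1]{Ch}}]
\label{thm:chen}
Let $Z$ be a closed hyperbolic manifold of dimension $q\ge1$ whose
fundamental group is virtually RFRS. Then $b_j(\pi_1(Z);\kk)=0$ for every
field $\kk$, unless $2j=q$.
\end{theorem}

\subsection{A tower of covers}
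\label{subsec:tower}

Let $M$ be a closed arithmetic hyperbolic manifold of simplest type, of
dimension $n\ge4$. By Bergeron, Haglund, and Wise \cite{BHW}, there is a
locally finite, $\pi_1(M)$-invariant family of hyperplanes in $\HH^n$, with
cocompact and separable stabilizers, such that the action on the dual cube
complex is proper, cocompact, and virtually special. We call the images of
these hyperplanes {\em walls}.

Two hyperplanes of the family, restricted to an intersection of zero or
more others, can meet at only finitely many angles. Let $\theta>0$ be the
least nonzero one. Choose $\rho$ so large that every bi-infinite broken
geodesic in $\HH^n$, with segments of length at least $\rho$ and interior
angles at least $\theta$, is a quasi-geodesic. Replacing $M$ by a finite
orientable cover, we may assume the following.
\begin{enumerate}
\item[(W1)] Each wall is embedded and co-oriented.
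\item[(W2)] Let $A$ be the right-angled Artin group generated by the walls,
in which two walls commute when they meet. Then the homomorphism
$\kappa\colon\pi_1(M)\to A$ which records the signed crossings of a loop is
injective \cite{HW}.
\item[(W3)] Distinct lifts to $\HH^n$ of the same wall are at distance at
least $\rho$.
\end{enumerate}
These conditions pass to finite covers, whose walls are the components of
the preimages of the walls of $M$.

From now on, $G=\pi_1(M)$. We define finite covers $M_l$, with groups
$G_l$, starting from $M_0=M$. Enumerate the walls of $M_l$, let
$\alpha_l\colon G_l\to\Z^{r_l}$ list the intersection numbers with them,
and put
\[
K_0=G,\qquad K_{l+1}=\ker\alpha_l,\qquad G_{l+1}=\ker(\alpha_l\bmod 2).
\]
A {\em wall character}\/ of $G_l$ is an integer combination of the
coordinates of $\alpha_l$. Its restriction to $G_{l+1}$ is again a wall
character. Hence $K_{l+1}\le K_l\le G_l$. All these subgroups are normal in
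$G$, and conjugation by an element of $G$ permutes the coordinates of
$\alpha_l$. Each quotient $K_l/K_{l+1}$ is free abelian of finite rank.

The next lemma is a form of Agol's RFRS property \cite{Ag} which involves
only wall characters.

\begin{lemma}
\label{lem:residual}
The intersection of the groups $K_l$ is trivial.
\end{lemma}

\begin{proof}
Suppose $g\neq1$ lies in every $G_l$. Let $\kappa_l\colon G_l\to A_l$ be
the embedding (W2) for $M_l$, and let $s_l\geq 1$ be the number of distinct
generators in a reduced word for $\kappa_l(g)$. The numbers $s_l$ are
bounded by the number of crossings of a fixed loop representing $g$. We
reach a contradiction by showing that $s_{l+1}>s_l$.

A point of $M_{l+1}$ off the walls has a parity vector, which counts
modulo~$2$ the crossings with each wall of $M_l$ along a path from the
basepoint. Give a wall of $M_{l+1}$ lying over $x$ the label $(x,\lambda)$,
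where $\lambda$ is the parity vector on its negative side, restricted to
$x$ and to the walls disjoint from $x$. This defines a homomorphism from
$A_{l+1}$ to the right-angled Artin group on the labels, in which two
labels commute when the underlying walls are distinct and meet. The labels
along a word can be read from its prefixes, compatibly with commutations
and cancellations. So the image of $\kappa_{l+1}(g)$ is obtained by
labelling a reduced word for $\kappa_l(g)$, and the labelled word is still
reduced.

Since $g\in G_{l+1}$, some generator occurs twice in this word. Choose two
occurrences of the same generator $x$ that are as close as possible, so
that the generators between them are distinct from one another and from
$x$. If the two occurrences have the same sign, their labels differ in the
coordinate $x$. Otherwise, some generator $y$ between them does not commute
with $x$, and their labels differ in the coordinate $y$. In both cases
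there are more than $s_l$ labels, so $s_{l+1}>s_l$.
\end{proof}

\subsection{Complements of walls}
\label{subsec:complements}

Fix $l$ and a field $\kk$. In this subsection, homology is taken in the
local system on $M_l$ defined by $D_G$. A {\em flat}\/ is a component of an
intersection of zero or more walls of $M_l$. Flats are closed and totally
geodesic, so by Theorem~\ref{thm:chen} the homology of a flat lies in its
middle degree.

We pass from the flats to the complement one stratum at a time. Arguments
of this kind are used for complex arrangements in \cite{DJL, DS}, and for
walls in real manifolds in \cite{AOS}. The following lemma lets us go one
degree beyond the range given by a dimension count.

\begin{lemma}
\label{lem:inj}
Let $Z$ be a flat of dimension $q\ge2$, and let $W_1,W_2$ be walls not
containing $Z$. Let $C$ be the compact manifold obtained by cutting $Z$
along $W_1\cup W_2$. Then each component $Y$ of $\partial C$, with its path
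metric, is a closed hyperbolic $(q-1)$-manifold, and $\pi_1(Y)\to G$ is
injective.
\end{lemma}

\begin{proof}
The corners of $C$ have codimension $2$. Thus $Y$ is assembled from compact
hyperbolic manifolds, its faces, by isometries of their totally geodesic
boundaries. This proves the first claim.

A nontrivial conjugacy class in $\pi_1(Y)$ is represented by a closed
geodesic of $Y$. If that geodesic stays inside a face or a corner, it is a
closed geodesic of $M_l$. Otherwise it crosses corners transversely, and
its lift to $\HH^n$ is a bi-infinite broken geodesic. A segment lying over
$W_1$ joins two distinct lifts of $W_2$, and conversely, so each segment
has length at least $\rho$ by (W3). If the geodesic meets a corner of
dihedral angle $\gamma$ at an angle $\beta$, then the interior angle of the
lift has cosine $\sin^2\beta\cos\gamma-\cos^2\beta\le\cos\gamma$. That
angle is therefore at least $\theta$. Hence the lift is a quasi-geodesic,
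and the class is nontrivial in $G$.
\end{proof}

\begin{lemma}
\label{lem:complement}
Let $Z$ be a flat of dimension $q$, let $W_1,\dots,W_c$ be walls, and put
$Z^\circ=Z\smallsetminus(W_1\cup\dots\cup W_c)$. Then $H_j(Z^\circ)=0$ if
$2j+c<q$, and also if $2j+c=q$ and $c\ge2$.
\end{lemma}

\begin{proof}
We use induction on $c$, the case $c=0$ having been noted above. We may
assume that no $W_i$ contains $Z$. Let
$U=Z\smallsetminus(W_1\cup\dots\cup W_{c-1})$. The Thom isomorphism for the
two-sided hypersurface $U\cap W_c$ gives an exact sequence
\begin{equation}
\label{eq:gysin}
H_j(U\cap W_c)\longrightarrow H_j(Z^\circ)\longrightarrow H_j(U),
\end{equation}
in which the first map is the difference of the two push-offs. Since
$2j+(c-1)<q$, the last group vanishes. The space $U\cap W_c$ is a disjoint
union of flats of dimension $q-1$ with $c-1$ walls removed. So the first
group vanishes by induction, except possibly when $c=2$ and $q=2j+2$.

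In that case $Z^\circ$ is the interior of the manifold $C$ from
Lemma~\ref{lem:inj}, and both push-offs factor through $H_j(\partial C)$.
The components of $\partial C$ are $\pi_1$-injective, closed hyperbolic
manifolds of odd dimension. By Theorem~\ref{thm:chen} they are acyclic, and
so the first map in \eqref{eq:gysin} is zero.
\end{proof}

\subsection{Vanishing for kernels of wall characters}

For $c\geq 0$, set
\[
d(c)=\big\lfloor (n-\max\{c,2\})/2\big\rfloor .
\]

\begin{theorem}
\label{thm:vanish}
Let $L\le G_l$ be the common kernel of $c$ wall characters. Then
$b_j(L;\kk)=0$ for all $j\le d(c)$ and all fields $\kk$.
\end{theorem}

\begin{proof}
First suppose that the characters are dual to single walls
$W_1,\dots,W_c$. Stratify $M_l$ according to which of these walls contain a
point. A stratum $S$ of codimension $a$ is a component of a flat of
dimension $n-a$ with at most $c-a$ walls removed, and its normal bundle is
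trivial. Lemma~\ref{lem:complement} shows that $H_{j-a}(S)=0$. Indeed, for
$a>0$ we have $2(j-a)+(c-a)<n-a$, while for $a=0$ the hypothesis of the
lemma follows from $j\le d(c)$.

A loop in $S$ can be pushed off all the $W_i$, so the preimage of $S$ in
$L\backslash\HH^n$ is a disjoint union of copies of $S$. Filter
$L\backslash\HH^n$ by the open sets $U_a$ formed by the strata of
codimension at most $a$. By the Thom isomorphism, $H_j(U_a,U_{a-1})$ is a
direct sum of groups $H_{j-a}(S)$. Therefore $H_j(L;D_G)=0$.

For the general case we use a growth argument from the dimension theory of
crossed products, cf.~\cite{MP}. Let $K=K_{l+1}$ and $T=G_l/K\cong\Z^r$.
Since $d(c)$ is non-increasing, we may assume that $L/K$ has rank $s=r-c$.
The group $V=H_j(K;D_K)=H_j(G_l;D_K*T)$ is a left $D_K*T$-module. If
$K\le H\le G_l$, then (D2) and the flatness of Ore localization give
\begin{equation}
\label{eq:torsion}
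b_j(H;\kk)=0\iff V\text{ is a torsion module over }D_K*(H/K).
\end{equation}
Choose $r$ walls whose characters form a basis of $\mathrm{Hom}(T,\Q)$, and
let $t_1,\dots,t_r\in T$ be nonzero multiples of the dual basis vectors. By
the first case and (D1), the module $V$ is torsion over
$D_K*\langle t_i: i\in J\rangle$ for every set $J$ of $s$ indices. If
$s=0$, this says that $V=0$, so assume $s\ge1$.

Fix $v\in V$. For each $J$ choose a nonzero polynomial in the variables
$t_i$, $i\in J$, which kills $v$, and let $e_J\in\N^r$ be its leading
exponent in the degree-lexicographic order. Whenever $e\ge e_J$
coordinatewise, $t^ev$ is a $D_K$-linear combination of vectors $t^{e'}v$
with $e'\in\N^r$ preceding $e$. An exponent which dominates no $e_J$ has at
most $s-1$ coordinates exceeding the largest entry of the $e_J$. It follows
that the vectors $t^ev$ with $e\in[0,2R]^r$ span a space of dimension
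$O(R^{s-1})$. Multiplying by a monomial, we see that the same holds for
$e\in[-R,R]^r$. But the number of exponents $e\in[-R,R]^r$ with
$t^e\in L/K$ grows like $R^s$. So a nonzero element of $D_K*(L/K)$ kills
$v$, and \eqref{eq:torsion} completes the proof.
\end{proof}

\section{Fibering over the integers}
\label{sect:fiber}

\subsection{Rings of series}

Let $R$ be a nonzero commutative ring, and let
$\Psi=(\psi_1,\dots,\psi_r)$ be a sequence of characters $H\to\Z$. We write
$R\ser{H}_\Psi$ for the ring of formal sums $\sum r_hh$ whose support is
mapped by $\Psi$, with finite fibers, onto a lexicographically well-ordered
subset of $\Z^r$. For $r=1$ this is the Novikov ring. We need the following
theorem of Bieri--Renz, Sikorav, and Schweitzer.

\begin{theorem}[{\cite{BR, Bi}; see also \cite[Thm.~5.3]{Fi}}]
\label{thm:novikov}
Let $H$ be of type $\FP_d$, and let $\chi\colon H\to\Z$ be nonzero. If
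$H_j(H;\Z\ser{H}_{\pm\chi})=0$ for both signs and all $j\le d$, then
$\ker\chi$ is of type $\FP_d$.
\end{theorem}

In this section $d\ge0$, and a group of type $\FP_d$ comes with a free
resolution $P$ that is finitely generated through degree $d$. Chain maps
and homotopies are defined in degrees at most $d$, so they are given by
finitely many nonzero matrix entries. If $H_j(H;S)=0$ for $j\le d$, there
is a {\em contraction}\/ $h$ over $S$, with $\partial h+h\partial=1$ in
those degrees. Conversely, this homology vanishes as soon as some
invertible chain map is null-homotopic.

\begin{lemma}
\label{lem:merge}
Let $H$ be of type $\FP_d$, and suppose $H_j(H;R\ser{H}_{\pm\Psi})=0$ for
$j\le d$. Then there is a nonzero integer combination $\chi$ of the
$\psi_i$ such that $H_j(H;R\ser{H}_{\pm\chi})=0$ for $j\le d$.
\end{lemma}

\begin{proof}
Let $r\ge2$. Take a contraction over $R\ser{H}_\Psi$, and discard its terms
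of sufficiently large $\psi_1$-degree. We obtain a homotopy $h$ such that
$h$ and $u=1-\partial h-h\partial$ involve only finitely many
$\psi_1$-degrees, those of $u$ being positive. In each $\psi_1$-degree, the
values of $\psi_2$ are bounded below. So, for all large integers $e$, the
character $\psi'=e\psi_1+\psi_2$ is positive on the support of $u$. Put
$\Psi'=(\psi',\psi_3,\dots,\psi_r)$. The entries of $h$ lie in
$R\ser{H}_{\Psi'}$, and $1-u$ is invertible over that ring, by the
geometric series. The same argument applies to $-\Psi$, so for large $e$
the shorter sequence $\Psi'$ again satisfies the hypothesis.

Repeating this, we arrive at a single character $\chi$. It is nonzero,
because $H_0(H;RH)\ne0$.
\end{proof}

\subsection{A division ring and a valuation ring}
\label{subsec:rings}

We now attach rings to the tower of \S\ref{subsec:tower}. Over a field, the
construction is a variant of the one by Okun and Schreve \cite{OS}. We
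arrange it so that it also works $p$-adically.

By permuting the coordinates of $\alpha_i$ and changing their signs, we
obtain a finite, $G$-invariant set $\Omega_i$ of lexicographic orders on
$K_i/K_{i+1}$. Let $H\le G$ and $H_i=H\cap K_i$. For each $l$, define rings
by descending recursion on $i$:
\[
B^l_{l+1}(R)=RH_{l+1},\qquad
B^l_i(R)=\prod_{\prec\,\in\Omega_i}B^l_{i+1}(R)\ser{H_i/H_{i+1}}_\prec .
\]
Here each factor is the Malcev--Neumann ring of series with well-ordered
support, which completes the crossed product $B^l_{i+1}(R)*(H_i/H_{i+1})$.
The ring $RH_i$ embeds diagonally in $B^l_i(R)$. The normalizer of $H$ in
$G$ acts on $B^l_i(R)$ by transport of structure, permuting the factors.
The subgroup $H_i$ fixes each order in $\Omega_i$ and acts by inner
automorphisms, so the next crossed product is defined. Recall that a series
whose leading coefficient is a unit is itself a unit.

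There are inclusions $B_i^l(R)\subseteq B_i^{l+1}(R)$. We omit the
subscript when $i=0$. A hat denotes $p$-adic completion, for a given prime
$p$, and we put $\widehat B^l=\widehat{B^l(\Z)}$. This ring has no
$p$-torsion, and $\widehat B^l/p=B^l(\F_p)$. Finally, let
$\Psi_l=(\alpha_0,\dots,\alpha_l)$, a sequence of wall characters of $G_l$.

\begin{lemma}
\label{lem:descent}
Let $H'=H\cap G_l$. Then $H_j(H';R\ser{H'}_{\pm\Psi_l})$ is a direct
summand of $H_j(H;B^l(R))$, for either sign. The same holds for the
$p$-adic completions when $R=\Z$.
\end{lemma}

\begin{proof}
Let $B'$ be the ring $B^l(R)$ formed with $H'$ in place of $H$. We have
$H'_{l+1}=H_{l+1}$, and $H'_i/H'_{i+1}$ has finite index in $H_i/H_{i+1}$.
Splitting series along cosets at each stage gives
$B^l(R)=B'\otimes_{RH'}RH$, and so $H_j(H;B^l(R))=H_j(H';B')$. The group
$H'$ centralizes $K_i/K_{i+1}$ for all $i\le l$. Hence $B'$ is the direct
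product, over $\Omega_0\times\dots\times\Omega_l$, of the corresponding
rings of iterated series. Both rings $R\ser{H'}_{\pm\Psi_l}$ occur among
the factors. All these decompositions are finite, so they commute with
completion.
\end{proof}

Running the same recursion from $\bar B^l_{l+1}(R)=R$, we obtain rings
$\bar B^l_i(R)$ containing $R[H_i/H_{l+1}]$, and projections
$\pi_l\colon B^l_i(R)\to \bar B^l_i(R)$. Let $\kk$ be a field. The group
$H_i/H_{l+1}$ is poly-$\Z$, so its group algebra has an Ore ring of
fractions $\bar F^l_i(\kk)$. Looking at leading coefficients, we see by
descending induction on $i$ that $\bar F^l_i(\kk)$ embeds in
$\bar B^l_i(\kk)$, and that its elements are series with coefficients in
$\bar F^l_{i+1}(\kk)$.

There is a $p$-adic analogue. The elements of $\Z[H/H_{l+1}]$ not divisible
by $p$ form an Ore set: since this ring remains a domain modulo $p$, powers
of $p$ can be cancelled from any Ore relation. Let $\bar\OO^l$ be the
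localization. It is a local ring with
\[
\bar\OO^l/p=\bar F^l(\F_p)\quad\text{and}\quad\bar\OO^l[1/p]=\bar F^l(\Q).
\]
Its denominators are units modulo $p$ in the completion of $\bar B^l(\Z)$,
so $\bar\OO^l$ maps to that completion. The map is injective modulo $p$.
Hence it is injective, and its cokernel has no $p$-torsion.

We define
\begin{align*}
F_i(\kk)&=\Big\{x\in\bigcup\nolimits_l B^l_i(\kk) :
 \pi_l(x)\in \bar F^l_i(\kk)\text{ for all large $l$}\Big\},\\
\OO&=\Big\{x\in\bigcup\nolimits_l \widehat B^l :
 \pi_l(x)\in \bar \OO^l\text{ for all large $l$}\Big\}.
\end{align*}
These rings contain $\kk H_i$ and $\Z H$, respectively, and they are
invariant under the normalizer of $H$.

\begin{lemma}
\label{lem:dvr}
With this notation:
\begin{enumerate}
\item \label{v1} Each $F_i(\kk)$ is a division ring.
\item \label{v2} Every nonzero element of $\OO$ is a power of $p$ times a
unit.
\item \label{v3} If $b_j(H;\Q)=0$, then
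$H_j(H;F_0(\Q))=H_j(H;\OO[1/p])=0$. If $b_j(H;\F_p)=0$, then
$H_j(H;\OO/p)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{v1} Let $x\in F_i(\kk)\cap B^l_i(\kk)$ be nonzero. It is enough to
invert $x$ in some $B^{l'}_i(\kk)$, since the inverse then lies in
$F_i(\kk)$. We fix $l$ and use descending induction on $i$.

If $i=l+1$, then $x\in\kk H_{l+1}$. By Lemma~\ref{lem:residual}, the
support of $x$ injects into $H/H_{l'+1}$ for large $l'$. Taking leading
coefficients repeatedly, for any choice of orders, then ends with a
monomial. So $x$ is a unit of $B^{l'}_{l+1}(\kk)$.

Now let $i\le l$. By Lemma~\ref{lem:residual} again, $\pi_{l'}(x)\ne0$ for
large $l'$. This element lies in the division ring $\bar F^{l'}_i(\kk)$, so
it is a unit. Therefore $x$ has a nonzero component for each order in
$\Omega_i$. The leading coefficients of these components are finitely many
nonzero elements of $F_{i+1}(\kk)\cap B^l_{i+1}(\kk)$. By induction they
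become units at some common level, and then so does $x$.

\eqref{v2} Write a nonzero element of $\OO$ as $p^ey$, where
$y\in\widehat B^l$ is not divisible by $p$. The absence of $p$-torsion in
the cokernels above shows that $y\in\OO$. Its reduction modulo $p$ is a
nonzero element of $F_0(\F_p)$. By \eqref{v1} and completeness, $y$ is a
unit of some $\widehat B^{l'}$. For large $l''$, the element $\pi_{l''}(y)$
is then nonzero modulo $p$, hence a unit of $\bar\OO^{l''}$. Thus
$y^{-1}\in\OO$.

\eqref{v3} By \eqref{v2}, the rings $\OO/p$ and $\OO[1/p]$ are division
rings, and any finite matrix over $\Z H$ is equivalent over $\OO$ to a
diagonal matrix whose entries are zero or powers of $p$. Applying $\pi_l$,
we get the same diagonal form over $\bar\OO^l$ for large $l$. By (D3), the
ranks of the matrix over $\OO[1/p]$ and $\OO/p$ agree with its ranks over
$D_G$ for $\kk=\Q$ and $\kk=\F_p$, respectively. The same argument applies
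to $F_0(\Q)$. The claim follows, since the vanishing of a homology group
over a division ring is determined by the ranks of the finite submatrices
of the differentials.
\end{proof}

\begin{proposition}
\label{prop:series}
Let $L\le G$ be of type $\FP_d$.
\begin{enumerate}
\item \label{s1} Suppose $b_j(L;\Q)=0$ for $j\le d$. Then, for all large
$l$, the group $L'=L\cap G_l$ has no homology in degrees $j\le d$ with
coefficients in $\Q\ser{L'}_{\pm\Psi_l}$.
\item \label{s2} Suppose $K\lhd L$, with $L/K\cong\Z$, and
$b_j(K;\Q)=b_j(K;\F_p)=0$ for $j\le d$. Then, for all large $l$, the group
$K'=K\cap G_l$ has no homology in degrees $j\le d$ with coefficients in the
$p$-adic completion of $\Z\ser{K'}_{\pm\Psi_l}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{s1} Take $H=L$. By Lemma~\ref{lem:dvr}, there is a contraction over
$F_0(\Q)$. Its entries lie in $B^l(\Q)$ for large $l$, and
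Lemma~\ref{lem:descent} applies.

\eqref{s2} Take $H=K$, and form the crossed product $\Lambda=\OO*(L/K)$, so
that $H_*(L;\Lambda)=H_*(K;\OO)$. Suppose this homology first fails to
vanish in a degree $j\le d$, and call that homology group $V$. Since $L$ is
of type $\FP_d$, the $\Lambda$-module $V$ is finitely generated. By
Lemma~\ref{lem:dvr}, we have $V[1/p]=0$, so a power of $p$ kills $V$. On
the other hand, $V/pV$ embeds in $H_j(K;\OO/p)=0$. Hence $V=0$, a
contradiction.

There is therefore a contraction over $\Lambda$, and for large $l$ its
entries lie in $\widehat B^l*(L/K)$. So $H_j(K;\widehat B^l)=0$ for
$j\le d$, and Lemma~\ref{lem:descent} applies again.
\end{proof}

\subsection{The fibering theorem}

The contraction furnished by part \eqref{s2} moves only a bounded distance
in the direction of $L/K$, whatever the $p$-adic precision. This is what
allows us to remove the denominators from a rational contraction.

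\begin{theorem}
\label{thm:step}
Let $L$ be the common kernel of $c$ wall characters of some $G_{l_0}$.
Suppose $L$ is of type $\FP_d$, where $0\le d\le d(c+1)$. Then, for some
$l\geq l_0$, there is a wall character $\chi$ of $G_l$, nonzero on
$L\cap G_l$, such that $L\cap\ker\chi$ is of type $\FP_d$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:vanish}, Proposition~\ref{prop:series}\eqref{s1}, and
Lemma~\ref{lem:merge}, we may replace $L$ by its intersection with a term
of the tower and find a wall character $\varphi$, nonzero on $L$, with
$H_j(L;\Q\ser{L}_{\pm\varphi})=0$ for $j\le d$. Truncate the two
contractions and clear denominators. We obtain an integer $N\ge1$ and chain
maps $v_\pm$ over $\Z L$, both homotopic to multiplication by $N$, such
that $\pm\varphi\ge1$ on the support of $v_\pm$.

The group $K=L\cap\ker\varphi$ is the common kernel of $c+1$ wall
characters. By Theorem~\ref{thm:vanish}, we may choose $l$ so that the
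conclusion of Proposition~\ref{prop:series}\eqref{s2} holds for every prime
$p$ dividing $N$. Write $L'=L\cap G_l$, $K'=K\cap G_l$, and $\Psi=\Psi_l$,
and view the resolution $P$ of $L$ as a resolution for $L'$. Since $\Psi$
consists of characters of $L'$, we may form the ring
\[
S=\Z\ser{K'}_\Psi*(L'/K')\ \subseteq\ \Z\ser{L'}_{(\varphi,\Psi)} .
\]
It consists of the series involving only finitely many $\varphi$-degrees.

For each $p$ dividing $N$, there is a contraction $h_p$ over
$\widehat{\Z\ser{K'}_\Psi}*(L'/K')$. Together, these contractions involve
finitely many basis elements of $P$ and finitely many $\varphi$-degrees.
Given $a\ge1$, reduce each $h_p$ modulo the $p$-part of $N^a$, combine the
results by the Chinese remainder theorem, and lift to a homotopy $h$ over
$S$ involving the same basis elements and $\varphi$-degrees. Then
\[
1-\partial h-h\partial=N^aw ,
\]
where $w$ is a chain map over $S$ whose $\varphi$-degrees are bounded below
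independently of $a$. Since $v_+^a$ is homotopic to $N^a$, we have
\[
1\simeq N^aw\simeq v_+^a\circ w .
\]
As a matrix over $\Z L'$, the map $v_+^a$ has $\varphi$-degrees at least
$a$ minus a constant. So, for large $a$, all $\varphi$-degrees in
$v_+^a\circ w$ are positive. The null-homotopic chain map $1-v_+^a\circ w$
is then invertible over $\Z\ser{L'}_{(\varphi,\Psi)}$, and thus
\[
H_j\big(L';\Z\ser{L'}_{(\varphi,\Psi)}\big)=0\quad\text{for $j\le d$.}
\]
Using $v_-$, we get the same for $(-\varphi,-\Psi)$. The conclusion follows
from Lemma~\ref{lem:merge} and Theorem~\ref{thm:novikov}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fiber}]
Start with $L=G$, and apply Theorem~\ref{thm:step} for $c=0,\dots,n-1$ in
turn, with $d=d(c+1)$. This produces wall characters $\chi_1,\dots,\chi_n$,
each nonzero on the common kernel of its predecessors, such that the common
kernel of the first $c$ is of type $\FP_{d(c)}$. Restrict them all to a
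single term $\Gamma=G_l$ of the tower. This replaces each kernel by a
subgroup of finite index, which preserves both properties.
\end{proof}

\section{Applications}
\label{sect:apps}

\subsection{Measurable cohomology}

The next lemma transports cycles along a random one-ended forest, in the
spirit of \cite{CGMT}. Here the forest lies in an abelian quotient of the
group.

\begin{lemma}
\label{lem:forest}
Let $K\lhd L$ be countable groups, with $L/K\cong\Z^2$ and $K$ of type
$\FP_d$. Let $L$ act on a probability space $X$, preserving the measure,
with the uniform Bernoulli shift $\{1,2\}^{L/K}$ as a factor. Let $E$ be a
countable $L$-module, and put $V=L^0(X,E)$. If $H_j(K;V)=0$ for $j<d$, then
$H_j(L;V)=0$ for $j\le d$.
\end{lemma}

\begin{proof}
By the Lyndon--Hochschild--Serre spectral sequence, it is enough to show
that the coinvariants of $\Z^2$ on $H_d(K;V)$ vanish.

Let $t_1,t_2\in L$ lift a basis $e_1,e_2$ of $\Z^2$. Let $Q$ be a
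resolution of $\Z$ by free right $\Z K$-modules, finitely generated through
degree $d$. Choose chain maps $\vartheta_i\colon Q\to Q$ lifting the
identity of $\Z$, with $\vartheta_i(qg)=\vartheta_i(q)\,t_igt_i^{-1}$ for
$g\in K$. Then $T_i=\vartheta_i\otimes t_i$ is a chain map of
$Q\otimes_KV$ which induces the action of $t_i$ on homology. In degrees at
most $d$, a chain is a finite tuple of functions on $X$, the differential
is a finite matrix over $\Z K$, and $T_i$ is a finite matrix with entries
in $\Z[Kt_i]$. Consequently, multiplication by the indicator of a
$K$-invariant set $U\subseteq X$ commutes with the differential, and $T_i$
takes chains supported on $U$ to chains supported on $t_iU$.

Let $\varepsilon\colon X\to\{1,2\}$ be the Bernoulli coordinate at the
origin, and let $X_i=\varepsilon^{-1}(i)$. These sets are $K$-invariant.
Define a chain map by
\[
T=T_1\mathbf 1_{X_1}+T_2\mathbf 1_{X_2} .
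\]
Each $x\in X$ determines a directed graph on $\Z^2$, with an arrow from $a$
to $a+e_{\varepsilon(ax)}$. These arrows are independent and uniformly
distributed. For any $d$-chain $z$, the chain $T^kz$ is supported on the
set $U_k$ of those $x$ for which some directed path of length $k$ ends at
the origin.

The starting points of such paths form an interval in an antidiagonal of
$\Z^2$. Suppose that interval has $b\ge1$ points. Then $b-1$ points of the
preceding antidiagonal must lead into it, and two more do so independently,
each with probability $1/2$. So the size of the interval performs a lazy
simple random walk, absorbed at $0$. It follows that the sets $U_k$
decrease to a null set.

Now let $z$ be a $d$-cycle. The sum $w=\sum_{k\ge0}T^kz$ is finite at
almost every point, so it defines a $d$-chain, and $\partial$ and $T$ may
be applied to it term by term. Thus $w$ is a cycle, as are the chains
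$w_i=\mathbf 1_{X_i}w$, and
\[
z=w-Tw=(1-T_1)w_1+(1-T_2)w_2 .
\]
Hence the class of $z$ vanishes in the coinvariants.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:L0}]
Let $\Gamma=\Gamma_0\ge\Gamma_1\ge\dots\ge\Gamma_{2m}$ be the groups
constructed in the proof of Theorem~\ref{thm:fiber}. Then
$\Gamma_{2i-2}/\Gamma_{2i}\cong\Z^2$, and $\Gamma_{2i}$ is of type
$\FP_{m-i}$ for $1\le i\le m$. The shift action of $\Gamma$ on
\[
X=[0,1]^\Gamma\times\prod_{i=1}^m\{1,2\}^{\Gamma/\Gamma_{2i}}
\]
is free off a null set. Put $V=L^0(X,E)$. We claim that
$H_j(\Gamma_{2i};V)=0$ for $j<m-i$. This is vacuous for $i=m$, and
Lemma~\ref{lem:forest}, with $d=m-i$, passes from $i$ to $i-1$. For $i=0$
we find that $H_j(\Gamma;V)=0$ for $j<m$. Since $\Gamma$ is the group of a
closed, orientable, aspherical $2m$-manifold, Poincar\'e duality completes
the proof.
\end{proof}

\subsection{Random contractible complexes}

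To go from cohomology to complexes, we carry out the construction of
Eilenberg and Ganea \cite{EG} measurably.

\begin{proposition}
\label{prop:upper}
Let $\Gamma$ be as in Theorem~\ref{thm:L0}. If $m\ge3$, then
$\ed(\Gamma)\le m$.
\end{proposition}

\begin{proof}
Lift a triangulation of $\Gamma\backslash\HH^{2m}$, with ordered vertices,
to $\HH^{2m}$. Let $C_j$ and $Z_j$ be its groups of integral $j$-chains and
$j$-cycles. Take $E=Z_m$, and view $E$ as the submodule of constants in
$L^0(X,E)$. The boundary map $C_{m+1}\to E$ is then an equivariant
$(m+1)$-cocycle with values in $L^0(X,E)$. By Theorem~\ref{thm:L0}, it
equals $r\circ\partial$ for some $\Gamma$-map $r\colon C_m\to L^0(X,E)$.
Evaluating at points, and discarding an invariant null set, we obtain a
measurable family of retractions
\[
r_x\colon C_m\to Z_m,\qquad r_{gx}(gc)=g\,r_x(c).
\]

Let $Y$ be the $(m-1)$-skeleton of $\HH^{2m}$, together with a simplicial
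$(m-1)$-sphere attached at the first vertex of $\sigma$, for each
$m$-simplex $\sigma$ and each integer $i\ge1$. The complex $Y$ is
$(m-2)$-connected, and $m\ge3$, so by the Hurewicz theorem
\[
\pi_{m-1}(Y)=H_{m-1}(Y;\Z)=Z_{m-1}\oplus\bigoplus_{i\ge1}C_m .
\]
Define $\Phi_x\colon\bigoplus_{i\ge0}C_m\to H_{m-1}(Y;\Z)$ by
\[
\Phi_x(c_0,c_1,\dots)=
\big(\partial c_0,\ r_xc_0+(1-r_x)c_1,\ r_xc_1+(1-r_x)c_2,\ \dots\big).
\]
This is an isomorphism, since $C_m=Z_m\oplus\ker r_x$ and $\partial$ maps
$\ker r_x$ isomorphically onto $Z_{m-1}$. Attach to $Y$ an $m$-cell along
the class $\Phi_x(\sigma,i)$, for each basis element $(\sigma,i)$ of the
source. The resulting $m$-dimensional complex $\Sigma_x$ is simply
connected and acyclic, hence contractible.

It remains to make these attachments measurably and equivariantly. For each
element $\eta$ of the countable group $H_{m-1}(Y;\Z)$, fix a simplicial map
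$f_\eta$, from a triangulated sphere with ordered vertices to $Y$, which
represents $\eta$. Fix representatives $\sigma$ for the orbits of
$m$-simplices. For the cell $(g\sigma,i)$, attach the simplicial mapping
cone of $g\circ f_\eta$, where $\eta=\Phi_{g^{-1}x}(\sigma,i)$. Then
$(\Sigma_x)$ is a measurable, equivariant family of simplicial complexes of
dimension $m$. A fundamental domain for the vertices consists of orbit
representatives for the vertices of $Y$, together with the new vertices of
the cones for which $g=1$.
\end{proof}

\subsection{Lattices in $\SO(n,1)$}

Let $\Delta_n=\SO(n,1;\Z)$. This is a lattice in $\SO(n,1)$, and
$\Delta_n\le\Delta_{n+1}$. By Dodziuk's theorem \cite{Do} and Gaboriau's
proportionality principle \cite[Cor.~0.2]{Ga}, a lattice in $\SO(n,1)$ has
$\beta^{(2)}_j\ne0$ precisely when $2j=n$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m=\lceil n/2\rceil\ge3$. By (E1), it is enough to show that
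$\ed(\Delta_n)=m$. Closed arithmetic hyperbolic manifolds of simplest type
exist in every dimension, so Proposition~\ref{prop:upper}, (E1), and (E2)
give
\[
\ed(\Delta_{2m-1})\le\ed(\Delta_{2m})\le m .
\]
On the other hand, $\beta^{(2)}_{m-1}(\Delta_{2m-2})\ne0$, while
$\beta^{(2)}_{m-1}(\Delta_{2m-1})=0$. By (E3), it follows that
$\ed(\Delta_{2m-1})>m-1$. Thus both dimensions equal $m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) For $j>\lceil n/2\rceil$, this follows from Theorem~\ref{thm:main} and
(E2). If $n$ is odd and $j=\lceil n/2\rceil$, it follows from (E3), since
$\beta^{(2)}_j(\Gamma)=0$.

(2) The set of degrees in which the $\ell^2$-Betti numbers are nonzero is
an invariant of measure equivalence \cite[Thm.~6.3]{Ga}. This settles the
claim unless $n$ and $n'$ are both odd. In that case the ergodic dimensions
are $(n+1)/2$ and $(n'+1)/2$, by Theorem~\ref{thm:main} or, for $n'=3$, by
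\cite[Thm.~6.2]{CGMT}. Now apply (E1).
\end{proof}

\begin{remark}
\label{rem:four}
Theorem~\ref{thm:L0} holds for $m=2$, so the retractions $r_x$ exist in
dimension $4$ as well. The hypothesis $m\ge3$ enters only through the
Hurewicz theorem, in the proof of Proposition~\ref{prop:upper}. What is
missing from our argument for $\SO(4,1)$ is therefore the step from
cohomological dimension $2$ to geometric dimension $2$, as in the classical
theorem of Eilenberg and Ganea.
\end{remark}

\begin{thebibliography}{CGMT}

\bibitem[Ag]{Ag} I.~Agol, \emph{Criteria for virtual fibering}, J. Topol.
\textbf{1} (2008), 269--284.

\bibitem[AOS]{AOS} G.~Avramidi, B.~Okun, and K.~Schreve, \emph{Homology
growth, hyperbolization, and fibering}, Geom. Funct. Anal. \textbf{34}
(2024), 303--376.

\bibitem[BHW]{BHW} N.~Bergeron, F.~Haglund, and D.~T. Wise,
\emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond.
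Math. Soc. (2) \textbf{83} (2011), 431--448.

\bibitem[Bi]{Bi} R.~Bieri, \emph{Deficiency and the geometric invariants of
a group}, with an appendix by P.~Schweitzer, J. Pure Appl. Algebra
\textbf{208} (2007), 951--959.

\bibitem[BR]{BR} R.~Bieri and B.~Renz, \emph{Valuations on free resolutions
and higher geometric invariants of groups}, Comment. Math. Helv.
\textbf{63} (1988), 464--497.

\bibitem[Ch]{Ch} J.~G. Chen, \emph{The $\F_p$-Singer conjecture for
hyperbolic manifolds}, preprint (2026), arXiv:2612.35185.

\bibitem[CGMT]{CGMT} C.~T. Conley, D.~Gaboriau, A.~S. Marks, and R.~D.
Tucker-Drob, \emph{One-ended spanning subforests and treeability of
groups}, arXiv:2104.07431.

\bibitem[DJL]{DJL} M.~W. Davis, T.~Januszkiewicz, and I.~J. Leary,
\emph{The $\ell^2$-cohomology of hyperplane complements}, Groups Geom. Dyn.
\textbf{1} (2007), 301--309.

\bibitem[DS]{DS} G.~Denham and A.~I. Suciu, \emph{Local systems on
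complements of arrangements of smooth, complex algebraic hypersurfaces},
Forum Math. Sigma \textbf{6} (2018), e6.

\bibitem[Do]{Do} J.~Dodziuk, \emph{$L^2$ harmonic forms on rotationally
symmetric Riemannian manifolds}, Proc. Amer. Math. Soc. \textbf{77} (1979),
395--400.

\bibitem[EG]{EG} S.~Eilenberg and T.~Ganea, \emph{On the
Lusternik--Schnirelmann category of abstract groups}, Ann. of Math. (2)
\textbf{65} (1957), 517--518.

\bibitem[Fi]{Fi} S.~P. Fisher, \emph{Improved algebraic fibrings}, Compos.
Math. \textbf{160} (2024), 2203--2227.

\bibitem[Ga]{Ga} D.~Gaboriau, \emph{Invariants $\ell^2$ de relations
d'\'equivalence et de groupes}, Publ. Math. Inst. Hautes \'Etudes Sci.
\textbf{95} (2002), 93--150.

\bibitem[GN]{GN} D.~Gaboriau and C.~No\^us, \emph{On the top-dimensional
$\ell^2$-Betti numbers}, arXiv:1909.01633.

\bibitem[HW]{HW} F.~Haglund and D.~T. Wise, \emph{Special cube complexes},
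Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem[JZ]{JZ} A.~Jaikin-Zapirain, \emph{The universality of Hughes-free
division rings}, Selecta Math. (N.S.) \textbf{27} (2021), Paper No.~74.

\bibitem[Ki]{Ki} D.~Kielak, \emph{Residually finite rationally solvable
groups and virtual fibring}, J. Amer. Math. Soc. \textbf{33} (2020),
451--486.

\bibitem[MP]{MP} J.~C. McConnell and J.~J. Pettit, \emph{Crossed products
and multiplicative analogues of Weyl algebras}, J. London Math. Soc. (2)
\textbf{38} (1988), 47--55.

\bibitem[OS]{OS} B.~Okun and K.~Schreve, \emph{Orders and fibering},
arXiv:2403.16102.

\end{thebibliography}

\end{document}
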